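\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\begin{document}

\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\L{\mathcal{L}}
\def\D{\mathcal{D}}
\def\d{\textrm{div}}
\def\eps{\epsilon}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}

\title{Caffarelli's Dichotomy for the Normalized $p$-harmonic Obstacle Problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-negative solutions of
$$
\d\left(|\nabla u|^{p-2}\nabla u\right)=\chi_{\{u>0\}}\quad\textrm{ in }B_1\subset\R^n.
$$
For $p>2$ we prove Caffarelli's dichotomy outside a closed set of Hausdorff dimension strictly less than $n-1$: either the free boundary is $C^\infty$ near $x^0$, or the contact set in $B_r(x^0)$ lies in a slab of width $Cr^{1+\beta}$. In the plane the exceptional set is empty. For every $1<p<\infty$ the free boundary is $C^\infty$ near each point of the reduced boundary. The dichotomy itself is false whenever $1<p<2$ and $n\ge4$.
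\end{abstract}

\section{Introduction.}

Let $1<p<\infty$, $q=p/(p-1)$ and $n\ge2$. By a solution in an open set $D\subset\R^n$ we mean a function $u\in W^{1,p}_{loc}(D)$ such that
\begin{equation}\label{main}
\Delta_pu:=\d\left(|\nabla u|^{p-2}\nabla u\right)=\chi_{\{u>0\}},\qquad u\ge0\quad\textrm{ in }D.
\end{equation}
We write $\Omega=\{u>0\}$, $K=\{u=0\}$ and $\Gamma=\partial\Omega\cap D$. A point of $\Gamma$ is called \emph{regular} if at least one blow-up of $u$ there is a half-space solution $\frac1q(e\cdot x)_+^q$, $|e|=1$.

For $p=2$, Caffarelli \cite{C77,C98} proved that blow-ups are convex and that every free boundary point is either regular or a point where $K$ has density zero. For $p\ne2$ the equation degenerates along all of $\Gamma$, and much less is known. The free boundary is porous \cite{KKPS} and has locally finite $\H^{n-1}$-measure; see \cite{LS} for $p>2$ and \cite{CLRT} for more general operators. For other obstacles it may have corners \cite{FKR}.

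The strongest regularity result for (\ref{main}) that we know of is due to Andersson \cite{A}: if $p>2$, then $\Gamma$ is a $C^{1,\beta}$ graph near $\H^{n-1}$-almost every point of the reduced boundary of $\Omega$. The theorem in \cite{A} is phrased for almost every point of $\Gamma$, but its proof starts from a measure theoretic normal. It therefore does not treat points where $K$ has density zero, such as those of $\frac1q|x_n|^q$.

The difficulty with Caffarelli's method is that $u_{ee}$ is no longer a supersolution of the linearized equation. We also have no monotonicity formula. Our substitute is an improvement of convexity. If $\omega(u)$ measures how far $u$ is from being convex in $B_1$, then for $p>2$ and $0\in\Gamma$
\begin{equation}\label{intro}
\omega(u)\le\theta_0\quad\Longrightarrow\quad\omega\left(\rho^{-q}u(\rho\,\cdot)\right)\le\tfrac12\omega(u).
\end{equation}
Heuristically, non-convexity decays almost quadratically, while $u$ only decays like $|x|^q$ and $q<2$. The proof uses a three point function as in Korevaar \cite{K}, with a concave penalization as in Ishii and Lions \cite{IL}. Improvements of convexity for uniformly elliptic obstacle problems appear in \cite{C77,SY1}. A Carleson estimate then shows that the hypothesis of (\ref{intro}) holds at some scale, except on a set of small dimension. Carleson measures were brought to this problem in \cite{A}, although ours is a different one. In the plane we show that all global solutions are convex, using a first integral that goes back to Daskalopoulos and Savin \cite{DS}.

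Our main result is the following.

\begin{thm}\label{MainResult}
Let $u$ be a solution in $B_1$.
\begin{enumerate}
\item Let $1<p<\infty$. The regular points form a relatively open subset of $\Gamma$, and near each of them $\Gamma$ is a $C^\infty$ graph. Every point of $\Gamma$ at which $\Omega$ has a measure theoretic normal is regular.
\item Let $p>2$. There are $\beta,\delta>0$, depending only on $n$ and $p$, and a relatively closed set $E\subset\Gamma$ with $\H^{n-1-\delta}(E)=0$ such that the following holds. At each $x^0\in\Gamma\setminus E$ all blow-ups are convex, and either
\begin{enumerate}
\item $x^0$ is regular, or
\item there is a constant $C$ such that, for all small $r$, the set $K\cap B_r(x^0)$ lies between two parallel hyperplanes at distance $Cr^{1+\beta}$.
\end{enumerate}
\item If $p>2$ and $n=2$, then $E=\emptyset$.
\end{enumerate}
\end{thm}

Thus, for $p>2$, the non-regular points at which $K$ has positive upper density form a set of dimension at most $n-1-\delta$, and in the plane there are none. Below $p=2$ the dichotomy breaks down.

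\begin{thm}\label{Cone}
For every $1<p<2$ and $n\ge4$ there is a $q$-homogeneous solution in $\R^n$ with contact set $\{x_1^2+x_2^2+x_3^2\le\tau^2x_4^2\}$ for some $0<\tau<\infty$. In particular the origin is not regular, although $K$ has positive density there.
\end{thm}

Axially symmetric cones for the Alt--Phillips problem, another deformation of the obstacle problem, were constructed by Savin and Yu \cite{SY2}.

We have not been able to decide whether $E$ is always empty when $p>2$ and $n\ge3$, nor whether the dichotomy holds when $p<2$ and $n\le3$. We do not claim that $\Gamma$ is a graph near points of type (b).

The paper is organized as follows. Section \ref{sec:reg} collects known results. Sections \ref{sec:global} and \ref{sec:regular} treat global solutions and regular points for all $p$. We prove (\ref{intro}) in Section \ref{sec:convex} and estimate $E$ in Section \ref{sec:Carleson}. Section \ref{sec:plane} deals with the plane, Section \ref{sec:cone} proves Theorem \ref{Cone}, and Section \ref{sec:final} completes the proof of Theorem \ref{MainResult}.

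\subsection{Notation.}
\begin{enumerate}
\item A constant is universal if it depends only on $n$ and $p$. Unless stated otherwise, $c$ and $C$ are positive and universal.
\item We write $u_{x,r}(y)=r^{-q}u(x+ry)$. A blow-up at $x\in\Gamma$ is a locally uniform limit of $u_{x,r_j}$ with $r_j\to0$. A global solution is a solution in $\R^n$.
\item $w=(qu)^{1/q}$, $g=|\nabla u|$, $H=D^2u$ and $u_e=e\cdot\nabla u$.
\item $A:B=\sum A_{ij}B_{ij}$, and $x=(x',x_n)$.
\item We fix $\alpha$ with $1<\alpha<\min(2,p-1)$ if $p>2$, and $1<\alpha<p$ if $p\le2$.
\end{enumerate}

\section{Regularity and known results.}\label{sec:reg}

The first lemma is standard. It follows from the Harnack inequality \cite{S}, the $C^{1,\alpha_0}$ estimates of \cite{DiB,T} and comparison with $c|y-x|^q$; see \cite{KKPS}.

\begin{lem}\label{basic}
Let $u$ be a solution in $B_{2r}(x)$.
\begin{enumerate}
\item For a universal $\alpha_0>0$ we have $\|u_{x,r}\|_{C^{1,\alpha_0}(B_1)}\le C(1+r^{-q}u(x))$.
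\item If $x\in\overline\Omega$, then $\sup_{B_r(x)}u\ge u(x)+cr^q$.
\item $u$ is real analytic in $\{\nabla u\ne0\}$, which is a subset of $\Omega$.
\end{enumerate}
A locally bounded sequence of solutions $u_j$ has a subsequence converging in $C^1_{loc}$ to a solution $u_0$, and the convergence is smooth in $\{\nabla u_0\neq0\}$. Limits of free boundary points are free boundary points. Each compact subset of the interior of $\{u_0=0\}$ lies in $\{u_j=0\}$ for large $j$.
\end{lem}

By a diagonal argument, a blow-up at the origin of a blow-up of $u$ at $x^0$ is again a blow-up of $u$ at $x^0$.

In $\{\nabla u\ne0\}$ the equation reads
\begin{equation}\label{nondiv}
a(\nabla u):H=f(\nabla u),\qquad a(\xi)=I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2},\qquad f(\xi)=|\xi|^{2-p}.
\end{equation}
Its linearization is $\L\phi=a(\nabla u):D^2\phi+b\cdot\nabla\phi$, where $b$ is the gradient of $\xi\mapsto a(\xi):H-f(\xi)$ at $\xi=\nabla u$. We have
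\begin{equation}\label{lin}
|H|\ge cg^{2-p},\qquad|b|\le C\frac{|H|}g,\qquad\L u_e=0,\qquad\L g^\alpha\ge cg^{\alpha-2}|H|^2.
\end{equation}
The last inequality holds because $\L g^\alpha=D^2(|\xi|^\alpha):(HaH)$ and $\alpha>1$.

We quote two further results.

\begin{lem}[\cite{ATU}]\label{ATU}
If $n=2$, $p>2$ and $|\Delta_pu|\le1$ in $B_1$, then
$$[\nabla u]_{C^{q-1}(B_{1/2})}\le C(1+\|u\|_{L^\infty(B_1)}).$$
\end{lem}

\begin{lem}[{\cite[Theorem 1.2]{CT}}]\label{CT}
Let $B_1^+=B_1\cap\{y_n>0\}$, $0<\beta<1$ and $h\in C^{1,\beta}(\overline{B_1^+})$. Let $G$ be smooth and uniformly convex in a ball containing $\nabla h(\overline{B_1^+})$. If $\d(y_n^qDG(\nabla h))=0$ in $B_1^+$ and $y_n^qDG(\nabla h)\cdot e_n\to0$ as $y_n\to0$, then $h\in C^\infty(\overline{B_{1/2}^+})$.
\end{lem}

We also need an elementary remark.

\begin{lem}\label{line}
A solution in a ball which satisfies $H\ge0$ in $\{\nabla u\ne0\}$ is convex.
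\end{lem}
\textsl{Proof:} Along a segment with direction $e$, the function $u_e$ is continuous, and it is locally non-decreasing wherever it is not zero. Hence it is non-decreasing. \qed

\section{Global Solutions.}\label{sec:global}

The passage from $u$ to $w$ is familiar from the Alt--Phillips problem \cite{AP}. Since $|\nabla u|^{p-2}\nabla u=w|\nabla w|^{p-2}\nabla w$, we have
\begin{equation}\label{weq}
w\,\Delta_pw=1-|\nabla w|^p\quad\textrm{ in }\Omega.
\end{equation}
The next lemma is a gradient bound of Modica's type \cite{M,CGS}.

\begin{lem}\label{modica}
A global solution satisfies $|\nabla w|\le1$ in $\Omega$. In particular $w$ is $1$-Lipschitz in $\R^n$, and $\Delta_pw\ge0$ in $\Omega$.
\end{lem}
\textsl{Proof:} Lemma \ref{basic} with $r=w(x)$ shows that $M=\sup_\Omega|\nabla w|$ is finite. Suppose $M>1$. Take $x^j$ with $|\nabla w(x^j)|\to M$ and pass to a limit of $u_{x^j,w(x^j)}$. We may then assume that $w(0)=1$ and that $|\nabla w|$ attains its maximum $M$ at $0$. So $D^2w\nabla w=0$ at $0$.

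Write $\Delta_pw=A_{ij}(\nabla w)w_{ij}$ and differentiate (\ref{weq}), divided by $w$, in the direction $\nabla w$. At the origin this gives
$$
0\ge\tfrac12A_{ij}\partial_{ij}|\nabla w|^2-A_{ij}w_{ik}w_{jk}=(M^p-1)M^2>0,
$$
a contradiction. \qed

\vspace{2mm}
The following lemma supplies the direct classification argument that was asked for in the introduction of \cite{A}.

\begin{lem}\label{half}
If $u$ is a global solution, $0\in\Gamma$ and $u=0$ in $\{x_n\le0\}$, then $u=\frac1q(x_n)_+^q$.
\end{lem}
\textsl{Proof:} By Lemma \ref{modica}, $w\le(x_n)_+$. Suppose that equality does not hold everywhere. Near a point where $w=x_n>0$ the function $w$ is smooth and $\nabla w\ne0$. So the strong maximum principle gives $w<x_n$ in $\{x_n>0\}$.

For $y=(y',1)$ with $|y'|\le1$, compare $w$ in $B_1(y)\setminus B_{1/2}(y)$ with Hopf's barrier $x_n-\eps(e^{-M|x-y|^2}-e^{-M})$. This function is $p$-superharmonic if $M$ is large and then $\eps$ is small. It follows that $w\le(1-\eps')(x_n)_+$ near $0$ for some $\eps'>0$.

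A blow-up at $0$ is therefore a global solution that vanishes in $\{x_n\le0\}$ and has $\lambda:=\sup_{x_n>0}w/x_n\in(0,1)$. After tangential translations, rescalings and a further limit, we may assume that this supremum is attained at $e_n$. There $\nabla w=\lambda e_n$ and $D^2w\le0$, which contradicts (\ref{weq}). \qed

\section{Regular Points.}\label{sec:regular}

We adapt Caffarelli's directional monotonicity argument (see \cite{C98}). The drift $b$ is unbounded, so we use $g^\alpha$ where the classical argument uses $u$.

\begin{lem}\label{mono}
For each $M\ge1$ there is $\eps(M)>0$ with the following property. Let $u$ be a solution in $B_2$ with $0\in\Gamma$, and let $e\in\R^n$. If $u_e\ge-Mg$ and $u_e\ge g^\alpha-\eps(M)$ in $B_1$, then $u_e\ge g^\alpha$ in $B_{1/2}$.
\end{lem}
\textsl{Proof:} Constants may depend on $M$. Recall that $g\le C$ in $B_1$. Fix $x^0\in B_{1/2}$ and an even integer $N\ge1/(p-\alpha)$, and put
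$$
\zeta=|2(x-x^0)|^N,\qquad\Theta=u_e-g^\alpha+\eps\zeta.
$$
Then $\Theta\ge0$ on $\partial B_{1/2}(x^0)$. Suppose that $\Theta$ has a negative minimum in $B_{1/2}(x^0)$. At that point $g>0$ and $\eps\zeta\le Cg$. Hence $\eps|\nabla\zeta|\le C\eps^{1/N}g^{1-1/N}$ and $\eps|D^2\zeta|\le C\eps^{2/N}g^{1-2/N}$. By (\ref{lin}),
$$
0\le\L\Theta\le-cg^{\alpha-2}|H|^2+C\eps^{1/N}g^{-1/N}|H|+C\eps^{2/N}g^{1-2/N}.
$$
For $Y=g^{\alpha-2+1/N}|H|$ this reads $cY^2\le C\eps^{1/N}Y+C\eps^{2/N}g^{\alpha-1}$. But $Y\ge cg^{\alpha-p+1/N}\ge c$, so we get a contradiction if $\eps$ is small. Thus $\Theta(x^0)\ge0$. \qed

\begin{cor}\label{open}
There is a universal $d_0>0$ with the following property. Let $u$ be a solution in $B_2$ with $0\in\Gamma$. If $u_e\ge0$ in $B_1$ and $u_e\ge\mu>0$ in $B_1\cap\{g\ge d_0\}$, then $u_{e'}\ge0$ in $B_{1/2}$ whenever $|e'-e|\le c\mu$.
\end{cor}
\textsl{Proof:} Let $C_0\ge1$ be a universal bound for $g$ in $B_1$. Put $\lambda=\mu/(2C_0^\alpha)$ and choose $d_0$ with $d_0+d_0^\alpha\le\eps(1)$. If $|e'-e|\le\lambda$, then $u_{e'}\ge-\lambda g$ in $B_1$, and $u_{e'}\ge\lambda g^\alpha$ where $g\ge d_0$. So Lemma \ref{mono} applies to $e'/\lambda$ with $M=1$. \qed

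\begin{prop}\label{smooth}
Near a regular point, $\Gamma$ is a $C^\infty$ graph consisting of regular points.
\end{prop}
\textsl{Proof:} Assume that $U=\frac1q(x_n)_+^q$ is a blow-up at $0$. If $|e|=1$ and $e\cdot e_n\ge\kappa>0$, then $U_e\ge\kappa|\nabla U|^\alpha$ in $B_1$. Apply Lemma \ref{mono} to $e/\kappa$ and a rescaling of $u$ that is close to $U$. We find that for every $\kappa>0$ there is a ball about $0$ in which $u_e\ge0$ for all such $e$. In particular, near $0$, $\Omega$ is the region above a Lipschitz graph.

Let $x^j\to0$ in $\Omega$, and write $x^j=z^j+r_je_n$ with $z^j\in\Gamma$. Any limit of $u_{z^j,r_j}$ is non-decreasing in every direction $e$ with $e\cdot e_n>0$, so it equals $U$ by Lemma \ref{half}. Hence $\nabla w(x)\to e_n$ as $x\to0$ in $\Omega$. We restrict attention to a neighborhood of $0$ in which $|\nabla w-e_n|$ is small.

Fix $i<n$, a point $z\in\Gamma$ and a small $r$, and put $v=u_{z,r}$. Let $m_1$ and $m_2$ be the infimum and supremum of $v_i/v_n$ in $\{v>0\}\cap B_2$. Suppose that $v_i/v_n\ge(m_1+m_2)/2$ at $e_n/2$; the other case is symmetric. Then $v_i-m_1v_n$ is a non-negative solution of the linearized equation, whose coefficients are bounded away from the free boundary. By Harnack's inequality it is at least $c(m_2-m_1)$ in $B_1\cap\{|\nabla v|\ge d_0\}$. Corollary \ref{open} gives $v_i/v_n\ge m_1+c(m_2-m_1)$ in $\{v>0\}\cap B_{1/2}$. Iterating, there is $\beta'\in(0,1)$ such that
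\begin{equation}\label{osc}
\mathop{\rm osc}_{\Omega\cap B_r(z)}\frac{u_i}{u_n}\le Cr^{\beta'}.
\end{equation}
Here and in the rest of the proof $C$ may depend on $u$.

We now use the hodograph transform, as in \cite{CT}. Put $y=(x',w(x))$ and write $x_n=h(y)$. The energy $\int(\frac1p|\nabla u|^p+u)\,dx$ becomes $\int y_n^qG(\nabla h)\,dy$, where
$$
G(\xi)=\tfrac1p(1+|\xi'|^2)^{p/2}\xi_n^{1-p}+\tfrac1q\xi_n.
$$
Therefore $\d(y_n^qDG(\nabla h))=0$ for $y_n>0$. The gradient $\nabla h$ is close to $e_n$, and $D^2G(e_n)={\rm diag}(1,\dots,1,p-1)$.

For $i<n$ the function $h_i=-u_i/u_n$ solves the linearized equation. So (\ref{osc}) and interior estimates in $B_{y_n/2}(y)$ give $|\nabla h_i|\le Cy_n^{\beta'-1}$. Writing $G_n=\partial G/\partial\xi_n$, the equation now yields
$$
\left|\partial_n\left(y_n^qG_n(\nabla h)\right)\right|\le Cy_n^{q+\beta'-1}.
$$
Integrating from $y_n=0$ we get $|G_n(\nabla h)|\le Cy_n^{\beta'}$, and then $|h_{nn}|\le Cy_n^{\beta'-1}$. Thus $h$ is $C^{1,\beta'}$ up to $\{y_n=0\}$, and it is smooth by Lemma \ref{CT}. Finally $G_n(\nabla h)=\frac1q(1-|\nabla w|^p)$ vanishes on $\{y_n=0\}$. So $|\nabla w|=1$ on $\Gamma$, and all nearby points of $\Gamma$ are regular. \qed

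\begin{prop}\label{fat}
Let $u$ be a convex global solution whose contact set has an interior point. Then every point of $\Gamma$ is regular.
\end{prop}
\textsl{Proof:} Let $0\in\Gamma$ and let $v$ be a blow-up at $0$. Its contact set is convex and contains the closed cone $\mathcal C=\overline{\bigcup_{r>0}K/r}$. By Lemma \ref{basic} its interior lies in $\mathcal C$, so it equals $\mathcal C$. The set $\{v>0\}=\R^n\setminus\mathcal C$ is connected, and $\nabla v\ne0$ there by convexity.

Let $-e\in\partial\mathcal C$. Since $v$ is convex and vanishes on the ray through $-e$, we have $v_e\ge0$. By the strong maximum principle, either $v_e\equiv0$ or $v_e>0$ in $\{v>0\}$. In the second case Corollary \ref{open} gives $v_{e'}\ge0$ in $B_{1/2}$ for all $e'$ near $e$. Then $-e$ is an interior point of $\mathcal C$, which is false.

Thus $v$ is invariant along the span of $\partial\mathcal C$, which has dimension at least $n-1$. So $\mathcal C$ is a half-space, and Lemma \ref{half} applies. \qed

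\section{Improvement of Convexity.}\label{sec:convex}

In this section and the next two, $p>2$. For $x,y\in\R^n$ and $t\in[0,1]$ we write $z=tx+(1-t)y$, $\ell=|x-y|$ and
$$
\D_u(x,y,t)=u(z)-tu(x)-(1-t)u(y).
$$
Let $\omega(u,r)$ be the maximum of $\D_u$ over $x,y\in\overline{B_r}$ and $t\in[0,1]$. Put $\omega(u)=\omega(u,1)$, so that $\omega(u_{0,r})=r^{-q}\omega(u,r)$.

\begin{prop}\label{improvement}
There are universal $\theta_0>0$ and $\rho\in(0,1/8)$ such that every solution in $B_2$ with $0\in\Gamma$ and $\omega(u)\le\theta_0$ satisfies $\omega(u_{0,\rho})\le\frac12\omega(u)$.
\end{prop}
\textsl{Proof:} Since $q<2$ and $p-\alpha>1$, we can fix $\gamma<1$ and an even integer $N$ with
$$
s:=3\gamma-1>q,\qquad\gamma(p-\alpha)>1,\qquad N\ge\max\left(\frac1{1-\gamma},\,2+\frac\alpha{p-1-\alpha}\right).
$$
Let $u_j$ be solutions in $B_2$, with the origin on their free boundaries, such that $0<\theta_j=\omega(u_j)\to0$. We may assume that $u_j\to u_0$ in $C^1(\overline{B_1})$, and then $u_0$ is convex in $B_1$. Since $s>q$, it is enough to prove that, with a universal $C$,
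\begin{equation}\label{goal}
\limsup_{j\to\infty}\frac{\omega(u_j,r)}{\theta_j}\le Cr^s\qquad\textrm{for }r\le1/8.
\end{equation}
Let $C_0$ be a universal bound for $|\nabla u_j|$ in $B_1$, and let $\L_0$ be the linearized operator of $u_0$.

\vspace{2mm}
\textsl{Step 1: The auxiliary functions.} Fix $\eps>0$. Put $\alpha'=\alpha/(\alpha-1)>2$ and
$$
\psi_j(k)=\frac{|k|^{\alpha'}}{\alpha'(\eps\theta_j)^{\alpha'-1}},\qquad\hat u_j(z)=\max_{|k|\le1/4}\big(u_j(z+k)-\psi_j(k)\big).
$$
By Young's inequality, $0\le\hat u_j-u_j\le C_1\eps\theta_j$ in $\overline{B_{1/2}}$, where $C_1=C_0^\alpha/\alpha$. With a large universal $L$, to be chosen below, let
$$
P(x,y,t)=L\big(t(1-t)\big)^\gamma\ell^s+(4\ell)^N.
$$
For $z\in\overline{B_{1/2}}$ define
$$
m_j(z)=\max\left\{\frac{\hat u_j(z)-tu_j(x)-(1-t)u_j(y)}{\theta_j}-P(x,y,t)\right\},
$$
where the maximum is over all $(x,y,t)$ with $tx+(1-t)y=z$ and $\ell\le1/4$. Then $0\le m_j\le1+C_1\eps$. Let $m(z)=\limsup_{j\to\infty,\,z'\to z}m_j(z')$, which is upper semicontinuous. In Steps 2--4 we prove the following claim, in which $c_0>0$ is universal.

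\vspace{2mm}
\noindent\textbf{Claim.} \textsl{Let $\varphi$ be $C^2$ near $z_0\in B_{1/2}$. If $m-\varphi$ has a local maximum at $z_0$ and $m(z_0)>2C_1\eps$, then $\nabla u_0(z_0)\ne0$ and $\L_0\varphi(z_0)\ge c_0L$.}
\vspace{2mm}

We may assume that the maximum is strict. Along a subsequence, $m_j-\varphi$ has local maxima at points $z_j\to z_0$ with $m_j(z_j)>2C_1\eps$. We drop the index $j$, and let $x,y,t,k$ realize the maxima defining $m_j(z_j)$ and $\hat u_j(z_j)$. By symmetry we assume $t\le1/2$, and we put $t_1=t$, $t_2=1-t$. In Steps 2--4, the constants $c$ and $C$ may depend on $\eps$, $L$ and $\varphi$.

\vspace{2mm}
\textsl{Step 2: The gradients at the three points.} We have
$$
\theta(C_1\eps+P)<\D_u(x,y,t)\le\min(\theta,\,2C_0t\ell).
$$
Hence $0<\ell<1/4$, $t\ge c\theta$ and $u(z)>0$.

Next, $\ell^N\le Ct$. This is clear if $t>1/4$. Otherwise put $x^*=(x+y)/2$. The triple $(x^*,y,2t)$ has the same $z$, and
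$$
\D_u(x,y,t)=\D_u(x^*,y,2t)+2t\,\D_u(x,y,\tfrac12)\le\D_u(x^*,y,2t)+2t\theta.
$$
Passing to this triple does not increase the first term of $P$, because $s\ge\gamma$. So maximality gives $(4\ell)^N-(2\ell)^N\le2t$, as claimed. It follows that $|\nabla_xP|=|\nabla_yP|\le Ct^\gamma$.

Put $\xi=\nabla u(z+k)$, $\eta_1=\nabla u(x)-\xi$ and $\eta_2=\nabla u(y)-\xi$. Varying $x$ and $y$ with $t$ and $k$ fixed, we get
$$
t_1\eta_1=-\theta(\nabla_xP+t_1\nabla\varphi),\qquad t_2\eta_2=-\theta(\nabla_yP+t_2\nabla\varphi).
$$
Since $\nabla_xP=-\nabla_yP$ and $t\ge c\theta$, this gives
\begin{equation}\label{eta}
t_1\eta_1+t_2\eta_2=-\theta\nabla\varphi(z),\qquad t_i|\eta_i|\le C\theta,\qquad|\eta_i|\le C\theta^\gamma.
\end{equation}

For large $j$ we have $|k|<1/4$. Also $k\ne0$, since otherwise $u(z+\cdot)\le u(z)+\psi$, contrary to Lemma \ref{basic}(2) and $\alpha'>q$. Thus $\xi=\nabla\psi(k)\ne0$, and $|k|=\eps\theta g^{\alpha-1}$, where now $g=|\xi|$. The Hessian $H=D^2u(z+k)$ satisfies
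$$
H\le D^2\psi(k)\le C\theta^{-1}g^{2-\alpha}I.
$$
Since $a(\xi):H=f(\xi)>0$, we obtain
\begin{equation}\label{Hbound}
cg^{2-p}\le|H|\le C\theta^{-1}g^{2-\alpha}.
\end{equation}
Hence $g\ge c\theta^{1/(p-\alpha)}$, and $|\eta_i|/g\to0$ by (\ref{eta}) and the choice of $\gamma$. In particular $u$ is smooth near $x$ and $y$. Call its Hessians at these points $H_1$ and $H_2$.

\vspace{2mm}
\textsl{Step 3: The second order inequality.} By (\ref{Hbound}) we can choose $\tau=c\theta g^{\alpha-2}$ so that $\tau|H|\le1/2$ and $\tau D^2\psi(k)\le I/2$. Put $k(z')=k+\tau H(z'-z)$ and
$$
\tilde u(z')=u(z'+k(z'))-\psi(k(z')).
$$
This function touches $\hat u$ from below at $z$, and its Hessian there is
$$
\hat H=H+2\tau H^2+\tau^2H^3-\tau^2HD^2\psi(k)H\ge H+\tau H^2.
$$
The function
$$
\Phi(x,y,t)=\tilde u(z)-\theta\varphi(z)-tu(x)-(1-t)u(y)-\theta P(x,y,t)
$$
has a local maximum at our triple. Translating $x$ and $y$ together shows that
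$$
X:=t_1H_1+t_2H_2-\hat H+\theta D^2\varphi\ge0.
$$

Now move the points $x,z,y$ independently along their common line. Let $e$ be its direction and $s_1<s_2<s_3$ their coordinates on it, so that $\ell=s_3-s_1$ and $\ell t=s_3-s_2$. Then $\ell P=LV^\gamma+4^N\ell^{N+1}$, where
$$
V=(s_2-s_1)(s_3-s_2)(s_3-s_1).
$$
The polynomial $V$ is harmonic in $(s_1,s_2,s_3)$, and $\partial_3V-\partial_1V\ge\ell^2$. The function $\ell(\Phi-\max\Phi)$ also has a local maximum at our triple. In it, the values at each of the three points are multiplied by a factor which does not depend on the coordinate of that point. Taking its Laplacian therefore gives
$$
\frac{X_{ee}}\theta\ge-\frac{\Delta(\ell P)}\ell=\frac{L\gamma(1-\gamma)V^{\gamma-2}|\nabla V|^2}\ell-2\cdot4^NN(N+1)\ell^{N-2}.
$$
Put
$$
Q=V^{\gamma-2}\ell^3=\big(t(1-t)\big)^{\gamma-2}\ell^{3\gamma-3}\ge1.
$$
If $L$ exceeds a universal constant, we get $X_{ee}\ge c_0L\theta Q$ with $c_0=\gamma(1-\gamma)/4$. Since $a(\xi)\ge I$ and $X\ge0$, we have $a(\xi):X\ge X_{ee}$. Therefore
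\begin{equation}\label{key}
c_0L\theta Q+\tau|H|^2\le\theta\,a(\xi):D^2\varphi+\sum_{i=1}^2t_i\big(a(\xi):H_i-f(\xi)\big).
\end{equation}

\vspace{2mm}
\textsl{Step 4: Passage to the limit.} We have $|D^2_xP|+|D^2_yP|\le CQ$. Varying $x$ alone, or $y$ alone, in $\Phi$ therefore gives $t_iH_i\ge-C(t_i|H|+\theta Q)I$. Moreover
$$
a(\xi+\eta_i):H_i=f(\xi+\eta_i)\le C|H|.
$$
Together these imply $t_i|H_i|\le C(t_i|H|+\theta Q)$. Using (\ref{eta}) and $|\eta_i|/g\to0$, we find
$$
t_i\,|a(\xi):H_i-f(\xi)|\le C\frac{|\eta_i|}g\,t_i\,(|H_i|+|H|)\le C\theta\frac{|H|}g+o(1)\theta Q.
$$
So (\ref{key}) yields
$$
Q+g^{\alpha-2}|H|^2\le C\left(1+\frac{|H|}g\right)\le C\frac{|H|}g,
$$
where we used $|H|/g\ge cg^{1-p}\ge c$. Thus $g^{\alpha+1-p}\le Cg^{\alpha-1}|H|\le C$. Since $\alpha<p-1$, we conclude that $g\ge c$, $|H|\le C$ and $Q\le C$.

Along a subsequence, $(x,y,t)$ therefore converges to a triple $(x_0,y_0,t_0)$ with $x_0\ne y_0$ and $0<t_0<1$. The gradient of $u_0$ has the same non-zero value at $x_0$, $y_0$ and $z_0$, and $u_j\to u_0$ smoothly near these points.

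The Hessians of $u_0$ at the three points also agree. Indeed, $-\D_{u_0}(\cdot,\cdot,t_0)$ is non-negative and vanishes at $(x_0,y_0)$, so its Hessian there is a non-negative form on $\R^n\times\R^n$. On the diagonal this form is given by the matrix
$$
t_0D^2u_0(x_0)+(1-t_0)D^2u_0(y_0)-D^2u_0(z_0).
$$
By (\ref{nondiv}) the product of this matrix with $a(\nabla u_0(z_0))$ has trace zero, so the matrix vanishes. Hence the diagonal lies in the kernel of the form, which means that $D^2u_0(x_0)=D^2u_0(z_0)=D^2u_0(y_0)$.

Now $|\eta_i|\le C\theta$, so $a(\xi):H_i-f(\xi)=-b_0\cdot\eta_i+o(\theta)$, where $b_0$ is the drift of $\L_0$ at $z_0$. By (\ref{eta}), the sum in (\ref{key}) equals $\theta\,b_0\cdot\nabla\varphi(z_0)+o(\theta)$. Dividing (\ref{key}) by $\theta$ proves the Claim.

\vspace{2mm}
\textsl{Step 5: A barrier.} Now let $g$ and $H$ refer to $u_0$. Put $C_2=2+C_0^\alpha$ and
$$
\Xi(z)=|2z|^N(C_2-g^\alpha).
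$$
Where $g>0$, (\ref{lin}) gives, with $Y=g^{\alpha-1}|H|\ge cg^{\alpha+1-p}$,
$$
\L_0\Xi\le C+|z|^{N-1}Yg^{-\alpha}\big(C-c|z|Y\big).
$$
The last term is positive only if $|z|Y\le C$. In that case $g^{-\alpha}\le C|z|^{-\alpha/(p-1-\alpha)}$, and the term is bounded by the choice of $N$. Hence $\L_0\Xi\le C_3$ in $B_{1/2}\cap\{g>0\}$ with a universal $C_3$. Fix $L>C_3/c_0$.

Suppose that $\max(m-\Xi)>2C_1\eps$. Since $\Xi\ge2$ on $\partial B_{1/2}$, the maximum is attained at an interior point $z_0$. If $g(z_0)>0$, we contradict the Claim with $\varphi=\Xi$. If $g(z_0)=0$, then $C_2|2z|^N$ touches $\Xi$ from above at $z_0$, and we contradict the Claim with this function.

So $m\le\Xi+2C_1\eps$. Since $\D_{u_j}/\theta_j\le m_j+P$, the left side of (\ref{goal}) is at most $Cr^s+2C_1\eps$. The constant $C$ does not depend on $\eps$, and (\ref{goal}) follows. \qed

\vspace{2mm}
For a solution $u$ in $D$ we define the \emph{exceptional set}
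$$
E(u)=\left\{x\in\Gamma;\;\omega(u_{x,r})\ge\theta_0\textrm{ whenever }0<2r<{\rm dist}(x,\partial D)\right\}.
$$
It is relatively closed in $\Gamma$, and no blow-up at a point of $E(u)$ is convex. Iterating Proposition \ref{improvement} gives the following corollary.

\begin{cor}\label{decay}
There is a universal $\kappa>0$ such that, for each $x\in\Gamma\setminus E(u)$, we have $\omega(u_{x,r})=O(r^\kappa)$ as $r\to0$. In particular all blow-ups at $x$ are convex.
\end{cor}

\section{A Carleson measure.}\label{sec:Carleson}

For a global solution let $d\mu=w^{-1}(1-|\nabla w|^p)\chi_\Omega\,dx$. By Lemma \ref{modica} this is a non-negative measure.

\begin{lem}\label{carleson}
We have $\mu(B_r(x))\le Cr^{n-1}$ for all $x$ and $r$. There is also a universal $c_1>0$ such that, for $x\in E(u)$ and $r>0$,
$$
\mu\big(B_r(x)\cap\{c_1r<w\le r\}\big)\ge c_1r^{n-1}.
$$
\end{lem}
\textsl{Proof:} Let $\zeta\ge0$ be a cut-off function. Test $\Delta_pw=\mu$ with $\zeta\min((w-\eps)_+/\eps,1)$. The term in which the second factor is differentiated has a favorable sign, and $|\nabla w|\le1$. Letting $\eps\to0$ gives $\int\zeta\,d\mu\le\int|\nabla\zeta|\,dx$, which proves the first estimate.

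For the second, we may take $x=0$ and $r=1$. Note that $w\le1$ in $B_1$. If no $c_1$ works, compactness gives a global solution with $\omega(u)\ge\theta_0$ and $|\nabla w|=1$ in $\Omega\cap B_1$. There $\Delta w=\Delta_pw=0$, so $|D^2w|^2=\frac12\Delta|\nabla w|^2=0$. Hence $D^2u\ge0$ in $\Omega\cap B_1$, and $u$ is convex in $B_1$ by Lemma \ref{line}. This is a contradiction. \qed

\begin{prop}\label{dimension}
There is a universal $\delta>0$ such that $\H^{n-1-\delta}(E(u))=0$ for every solution $u$.
\end{prop}
\textsl{Proof:} First let $u$ be global. Put $r_k=2^{-k}$, and let $N_k$ be the number of points in a maximal $2r_k$-separated subset of $E(u)\cap\overline{B_1}$. The intervals $(c_1r_k,r_k]$ have bounded overlap, so Lemma \ref{carleson} gives
$$
\sum_{k\ge0}N_kr_k^{n-1}\le C\mu(B_2)\le C.
$$
Hence there is a universal $k_0$ such that $N_k(8r_k)^{n-1}\le1/4$ for some $4\le k\le k_0$. The set $E(u)\cap\overline{B_1}$ is covered by $N_k$ closed balls of radius $2r_k$.

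If solutions $u_j$ in $B_j$ with $0\in E(u_j)$ converge to $u$, then limits of points of $E(u_j)$ belong to $E(u)$. By compactness there is therefore a universal $R_0\ge4$ with the following property. For any solution in $B_{R_0}$ with $0\in E$, the set $E\cap\overline{B_1}$ is covered by balls centered on it whose radii $\rho_i\in[2^{-k_0},1/2]$ satisfy $\sum\rho_i^{n-1}\le1/4$. With $\delta=1/k_0$ we get $\sum\rho_i^{n-1-\delta}\le1/2$. Rescaling each ball and iterating gives $\H^{n-1-\delta}(E\cap\overline{B_1})=0$, and the proposition follows by scaling. \qed

\section{Global Solutions in the Plane.}\label{sec:plane}

At saddle points of $u$, a Legendre transform turns (\ref{main}) into the Monge--Amp\`ere equation with a homogeneous right side studied in \cite{DS}. The homogeneous solutions and the function $J$ below come from that setting. We compare $u$ with an osculating homogeneous solution, in the spirit of \cite{GM}.

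\begin{prop}\label{plane}
If $n=2$ and $p>2$, then every global solution is convex.
\end{prop}
\textsl{Proof:} By Lemma \ref{line} and (\ref{nondiv}), it is enough to exclude points where $\nabla u\ne0$ and $\det H<0$. Suppose that such points exist.

\vspace{2mm}
\textsl{Step 1: A scale invariant quantity.} For $\xi\ne0$ let $A=|\xi|^{p-2}a(\xi)$, the Hessian of $|\xi|^p/p$. Consider the surface of symmetric matrices
$$
\mathcal S_\xi=\{H;\;A:H=1,\;\det H<0\}.
$$
For $H\in\mathcal S_\xi$ the eigenvalues of $HA$ satisfy $\mu_1<0$ and $\mu_2=1-\mu_1$. Put $M=A-H^{-1}$. The eigenvalues $1-1/\mu_i$ of $A^{-1}M$ are positive, different from $1$, and have product $1$. Reversing this computation shows that $H\mapsto M$ is a diffeomorphism of $\mathcal S_\xi$ onto $\{M>0;\;\det M=\det A,\;M\ne A\}$.

In the frame $\xi/|\xi|$, $\xi^\perp/|\xi|$ we can therefore write
\begin{equation}\label{M}
M=|\xi|^{p-2}\begin{pmatrix}(p-1)k^p&(p-1)k^{p-1}l\\(p-1)k^{p-1}l&k^{-p}+(p-1)k^{p-2}l^2\end{pmatrix},
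\end{equation}
and $(k,l)\in((0,\infty)\times\R)\setminus\{(1,0)\}$ are smooth coordinates on $\mathcal S_\xi$. Define
$$
J=l^2+k^2+\frac{k^{2-2p}}{p-1}.
$$
This function is proper on $(0,\infty)\times\R$, and its only critical point is $(1,0)$. We write $J[u]$ for its value at $(\nabla u,D^2u)$. It is invariant under the scaling $u\mapsto u_{x,r}$.

\vspace{2mm}
\textsl{Step 2: The infimum is attained.} Lemmas \ref{basic} and \ref{ATU}, applied to $u_{0,R}$ as $R\to\infty$, give $[\nabla u]_{C^{q-1}(\R^2)}\le C$. Choose points $x^j$ with $J[u](x^j)\to\inf J[u]$, and put
$$
r_j=|\nabla u(x^j)|^{p-1},\qquad U_j=u_{x^j,r_j}-u_{x^j,r_j}(0).
$$
Then $|\nabla U_j(0)|=1$, so $|\nabla U_j|\ge1/2$ in a ball of universal radius, and $|D^2U_j(0)|\le C$. This bound keeps $(k,l)$ away from $(1,0)$, and the bound on $J$ keeps it in a compact set.

A subsequence converges to a function $U\in C^1(\R^2)$ which is analytic and solves $\Delta_pU=1$ in $\{\nabla U\ne0\}$. After a rotation, $\nabla U(0)=e_1$. Moreover $\det D^2U(0)<0$, and $J[U]$ has a local minimum at $0$.

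\vspace{2mm}
\textsl{Step 3: $U$ is homogeneous.} Let $k(\phi)$ solve
$$
k''+k=k^{1-2p},
$$
where $(k(0),k'(0))$ are the coordinates of $D^2U(0)$. Then $J(k,k')$ is constant, so $k$ is periodic and $(k,k')$ never equals $(1,0)$. Use polar coordinates $\xi=\varrho(\cos\phi,\sin\phi)$ on the universal cover of $\R^2\setminus\{0\}$, and put
$$
v(\xi)=\frac{\varrho^p}p\big(1-k(\phi)^p\big),\qquad X=\nabla v.
$$
Differentiation gives $D^2v=A-M$, where $M$ is the matrix (\ref{M}) with $l=k'$. Hence $(D^2v)^{-1}\in\mathcal S_\xi$. Define $U_*$ near $0$ by
$$
U_*(0)=U(0),\qquad\nabla U_*\big(X(\xi)-X(e_1)\big)=\xi.
$$
Then $\Delta_pU_*=1$, the function $J[U_*]$ is constant, and $U-U_*=O(|x|^3)$.

Suppose that $U\not\equiv U_*$ near $0$. Let $\Pi$ be the leading Taylor polynomial of $U-U_*$, of degree $d\ge3$. Subtracting the two equations gives $A:D^2\Pi=0$, with $A$ evaluated at $e_1$. Also, extending $J$ smoothly off the surfaces $\mathcal S_\xi$,
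$$
J[U]-J[U_*]=B:D^2\Pi+O(|x|^{d-1}),
$$
where $B$ is the derivative of $J$ with respect to $H$ at the origin. The matrix $B$ is not a multiple of $A$, because $J$ has no critical point on $\mathcal S_{e_1}$.

In linear coordinates in which $A=I$, we have $\Pi={\rm Re}(c_1\zeta^d)$ and $B:D^2\Pi={\rm Re}(c_2\zeta^{d-2})$. Here $\zeta$ is the complex variable and $c_1,c_2\ne0$. So $J[U]-J[U_*]$ takes negative values arbitrarily close to $0$, contrary to minimality. Thus
\begin{equation}\label{ident}
\nabla U\big(X(\xi)-X(e_1)\big)=\xi
\end{equation}
near $e_1$. Since $U$ is analytic wherever $\nabla U\ne0$, the identity (\ref{ident}) extends to the whole cover.

\vspace{2mm}
\textsl{Step 4: The period.} The function $Y=k^2$ satisfies $(Y')^2=4F(Y)$, where
$$
F(Y)=JY-Y^2-\frac{Y^{2-p}}{p-1}.
$$
Since $p>2$, we have $F''<-2$. Hence $F>(Y-Y_1)(Y_2-Y)$ between the extreme values $Y_1<Y_2$ of $Y$. The period of $k$ is therefore
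$$
T=\int_{Y_1}^{Y_2}\frac{dY}{\sqrt{F(Y)}}<\pi.
$$

The map $X$ is homogeneous of degree $p-1$ and $\det DX<0$. So $X\ne0$, and $\arg X$ is a strictly decreasing function of $\phi$. Also $X(\varrho,\phi+T)$ is $X(\varrho,\phi)$ rotated by the angle $T$. Therefore $\arg X$ decreases by at least $2\pi-T>\pi$ over each period. It follows that $X(\varrho_1,\phi_1)=X(1,0)$ for some $\varrho_1>0$ and some $0<\phi_1<2T<2\pi$. Now (\ref{ident}) assigns two different values to $\nabla U(0)$, a contradiction. \qed

\section{A Singular Cone for $p<2$.}\label{sec:cone}

\textsl{Proof of Theorem \ref{Cone}:} It is enough to take $n=4$. Write $t=x_4$ and $r=|x'|$. We look for a $1$-homogeneous $w$ with $\{w=1\}=\{r=R(t)\}$, where $R$ is even. Put
$$
S=R-tR',\qquad\sigma=\frac S{\sqrt{1+R'^2}}.
$$
On $\{w=1\}$ we have $(w_r,w_t)=(1,-R')/S$, so $|\nabla w|=1/\sigma$. The Hessian of $w$ in the variables $(r,t)$ is $-S^{-3}R''\,(t,-R)\otimes(t,-R)$. Hence (\ref{weq}) is equivalent to
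\begin{equation}\label{ode}
\left(t^2+R^2+(p-2)\frac{(t+RR')^2}{1+R'^2}\right)R''=S^2\left(\frac2R-\sqrt{1+R'^2}\,\big(\sigma^{p-1}-\sigma^{-1}\big)\right).
\end{equation}
The coefficient of $R''$ is at least $(p-1)(t^2+R^2)$. We also note that
$$
S'=-tR'',\qquad\sigma'=-R''(t+RR')(1+R'^2)^{-3/2}.
$$

The constant $R_*=3^{1/p}$ solves (\ref{ode}). For $1<\rho<R_*$ consider the solution with $R(0)=\rho$ and $R'(0)=0$. It has $\sigma(0)=\rho>1$ and $R''(0)=(3-\rho^p)/\rho>0$. Let $[0,T_\rho)$ be the maximal interval on which $R''>0$ and $\sigma>1$. On this interval $S>0$, so $R/t$ decreases and $0\le R'<R/t$. Thus the solution does not blow up. If $T_\rho<\infty$, one of the following happens at $T_\rho$.
\begin{enumerate}
\item[(A)] $\sigma=1$. Then $R''>0$ by (\ref{ode}), and so $\sigma'<0$.
\item[(B)] $R''=0$. Then $\sigma>1$ and $S'=\sigma'=0$. Differentiating (\ref{ode}) shows that $R'''$ has the sign of $-2R'/R^2$, so $R'''<0$.
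\end{enumerate}
Both exits are transversal. So the parameters $\rho$ of types (A) and (B) form two disjoint open sets.

For $\rho=1$ we have $R''>0$ near $t=0$, and $\sigma<1$ for small $t>0$. By continuous dependence, all $\rho$ close to $1$ are of type (A).

As $\rho\to R_*$, the quotient $(R-R_*)/(R_*-\rho)$ converges in $C^2_{loc}$ to the solution of
$$
\big(R_*^2+(p-1)t^2\big)\eta''=(3p-2)t\eta'-3p\eta,\qquad\eta(0)=-1,\quad\eta'(0)=0.
$$
Differentiating twice, we see that $Z=\eta''$ satisfies
$$
\big(R_*^2+(p-1)t^2\big)Z''=(2-p)(tZ'-Z),\qquad Z(0)>0,\quad Z'(0)=0.
$$
Since $(tZ'-Z)'=tZ''$, the function $tZ'-Z$ solves a homogeneous linear first order equation, and so it stays negative. As $p<2$, it follows that $Z$ is strictly concave and eventually negative. On bounded intervals $\sigma\to R_*>1$. Hence all $\rho$ close to $R_*$ are of type (B).

By connectedness, $T_\rho=\infty$ for some $\rho$. For this solution $R'$ increases to a limit $\tau\in(0,\infty)$. Since $S>0$, the rays through the curve $r=R(t)$ sweep out $\{r>\tau|t|\}$ exactly once. So $w$ is well defined and smooth in this region, solves (\ref{weq}), satisfies $|\nabla w|<1$, and tends to zero at the boundary.

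Extend $w$ by zero and put $u=w^q/q$. The field $|\nabla u|^{p-2}\nabla u=w|\nabla w|^{p-2}\nabla w$ is continuous, vanishes on $\{r\le\tau|t|\}$, and has divergence $1$ elsewhere. Thus $u$ solves (\ref{main}). \qed

\section{The Dichotomy.}\label{sec:final}

\textsl{Proof of Theorem \ref{MainResult}:} If $\Omega$ has a measure theoretic normal at $x^0\in\Gamma$, then every blow-up at $x^0$ vanishes in a half-space whose boundary contains the origin. So part 1 follows from Lemma \ref{half} and Proposition \ref{smooth}.

Let $p>2$ and put $E=E(u)$. Proposition \ref{dimension} gives $\H^{n-1-\delta}(E)=0$. Proposition \ref{plane} gives $E=\emptyset$ when $n=2$, which is part 3.

It remains to prove the alternative at a point of $\Gamma\setminus E$, which we take to be the origin. Constants may now depend on $u$ and on this point. By Corollary \ref{decay}, all blow-ups are convex and $\omega(u,r)\le Cr^{q+\kappa}$ for small $r$. Put $\beta=\kappa/q$.

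Let $K_r$ be the convex hull of $K\cap\overline{B_r}$, and let $i(r)$ be its inradius. By Carath\'eodory's theorem, $u\le n\,\omega(u,r)$ in $K_r$. Lemma \ref{basic}(2) then shows that $u$ vanishes at all points of $K_r$ whose distance to $\partial K_r$ exceeds $Cr^{1+\beta}$.

Since $0\in K_r$, we have $\frac12K_r\subset K_r\cap\overline{B_{r/2}}$. Hence $K\cap\overline{B_{r/2}}$ contains a ball of radius $i(r)/2-Cr^{1+\beta}$ whenever this number is positive. Iterating and summing the errors, we obtain
$$
\frac{i(2^{-k}r)}{2^{-k}r}\ge\frac{i(r)}r-C_*r^\beta\qquad\textrm{for all }k\ge0.
$$

Suppose that the right side is positive for some small $r$. Then for all large $k$ the set $K\cap B_{2^{-k}r}$ contains a ball of radius comparable to $2^{-k}r$. So some blow-up is convex and has a contact set with an interior point. By Proposition \ref{fat} the origin is regular for this blow-up, and hence for $u$.

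Otherwise $i(r)\le C_*r^{1+\beta}$ for all small $r$. By John's lemma, a convex set of inradius $i$ lies in a slab of width $C(n)\,i$. This is alternative (b). \qed

\end{document}
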